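\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\He}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rz}{\mathcal{R}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Lo}{\mathcal{L}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Top}{Top}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}

\title{Riesz transforms and uniform rectifiability in the Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

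\begin{document}

\begin{abstract}
Let $\mu$ be an $s$-Ahlfors regular measure in the Heisenberg group $\He^n$. We prove that if the $s$-dimensional Riesz transform of Chousionis and Mattila is bounded in $L^2(\mu)$, then $\mu$ satisfies the strong geometric lemma with exponent $2$ and the bilateral weak geometric lemma with respect to homogeneous subgroups. This solves the David--Semmes problem for this operator, for all $s$ and $n$. If $s=1$, the support of $\mu$ lies in a regular curve. In higher dimensions horizontal and vertical subgroups can occur together, and a nonnegative kernel tells them apart.
\end{abstract}

\maketitle

\section{Introduction}

A Radon measure $\mu$ on a metric space, with support $E$, is \emph{$s$-regular} if $\diam E>0$ and there is a constant $C_0$ such that
$$C_0^{-1}r^s\le\mu(B(p,r))\le C_0r^s,\qquad p\in E,\quad 0<r\le\diam E.$$
David and Semmes \cite{DS1,DS2} showed that, for such measures in $\R^d$ and integer $s$, the $L^2(\mu)$-boundedness of all singular integral operators (SIOs) with smooth odd $s$-dimensional kernels is a geometric property, called uniform rectifiability. It is equivalent to a square Carleson estimate for the distance from $E$ to $s$-planes (the strong geometric lemma). It is also equivalent to two-sided approximation by $s$-planes at most places and scales (the bilateral weak geometric lemma).

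They asked whether the single Riesz kernel $x/|x|^{s+1}$ already detects this property. Mattila, Melnikov and Verdera \cite{MMV} proved that it does for $s=1$, and Nazarov, Tolsa and Volberg \cite{NTV} did so for $s=d-1$. A solution of the remaining cases was recently announced in \cite{O}. In this paper we treat the same problem in the Heisenberg groups.

We write $\He^n=\C^n\times\R$, with the product
$$(z,t)(z',t')=(z+z',t+t'+\omega(z,z')),\qquad \omega(z,z')=2\operatorname{Im}\langle z,z'\rangle,$$
and the dilations $\delta_r(z,t)=(rz,r^2t)$. The Kor\'anyi norm and metric are
$$N(z,t)=(|z|^4+t^2)^{1/4},\qquad d(p,q)=N(q^{-1}p).$$
There are two kinds of closed subgroups invariant under dilations, the \emph{homogeneous subgroups}. The \emph{vertical} ones are $V\times\R$, where $V$ is any real subspace of $\C^n$, and they have Hausdorff dimension $\dim V+2$. The \emph{horizontal} ones are $V\times\{0\}$, where $V$ is isotropic for $\omega$, and they have Hausdorff dimension $\dim V\le n$. Let $\G_s$ be the set of homogeneous subgroups of Hausdorff dimension $s$.

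Chousionis and Mattila \cite{CM} introduced the Riesz kernel and the truncated transforms
$$\Rz(z,t)=\left(\frac{z}{N(z,t)^{s+1}},\frac{t}{N(z,t)^{s+2}}\right),\qquad \Rz^\ve f(p)=\int_{d(p,q)>\ve}\Rz(q^{-1}p)f(q)\,d\mu(q).$$
They proved that $L^2(\mu)$-boundedness forces $s$ to be an integer, and forces $E$ to resemble a homogeneous subgroup along some sequence of scales at almost every point. They left open whether anything like uniform rectifiability follows. This was unclear even for $s=1$, where they noted the lack of an analogue of the curvature identity used in \cite{MMV}.

To state our answer we need two coefficients. For $p\in E$ and $r>0$ let
$$\beta(p,r)^2=\inf_{W\in\G_s,\ g\in E\cap B(p,r)}\ \frac1{r^s}\int_{B(p,r)}\dist\big(\delta_{1/r}(g^{-1}q),W\big)^2\,d\mu(q),$$
where $\dist$ is the Euclidean distance in $\R^{2n+1}$. For vertical $W$ the integrand equals $d(q,gW)^2/r^2$. For horizontal $W$ we obtain an $L^2$ version of the stratified $\beta$-numbers of Li \cite{Li}. Let also
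$$b\beta(p,r)=\inf_{W\in\G_s}\frac1r\Big(\sup_{q\in E\cap B(p,r)}d(q,pW)+\sup_{q\in pW\cap B(p,r)}d(q,E)\Big).$$

\begin{thm}\label{main}
Let $s>0$ and let $\mu$ be an $s$-regular measure in $\He^n$ such that the operators $\Rz^\ve$ are uniformly bounded in $L^2(\mu)$. Then $s$ is an integer, and for all $p_0\in E$, $0<r_0\le\diam E$ and $\eta>0$,
\begin{align}
\int_{B(p_0,r_0)}\int_0^{r_0}\beta(p,r)^2\,\frac{dr}r\,d\mu(p)&\le Cr_0^s,\label{sgl}\\
\int_{B(p_0,r_0)}\int_0^{r_0}\mathbf 1_{\{b\beta(p,r)>\eta\}}\,\frac{dr}r\,d\mu(p)&\le C_\eta r_0^s.\label{bwgl}
\end{align}
The constants depend only on $n$, $s$, $C_0$, the bound for the operators and, in \eqref{bwgl}, on $\eta$.
\end{thm}

For $s>n$ only vertical subgroups occur. Condition \eqref{sgl} is then the analogue of the condition that defines parabolic uniform rectifiability. It is a strong requirement, since it fails for some intrinsic Lipschitz graphs in $\He^1$ \cite{CLY}.

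Sets modelled on $\R^s$ are singled out by the nonnegative kernels of Chousionis and Li \cite{CL}. In dimension $s$ these are
$$K_a(p)=\frac{\Omega(p)^a}{N(p)^s},\qquad \Omega(z,t)=\frac{|t|^{1/2}}{N(z,t)},\qquad a>0.$$

\begin{corollary}\label{cor}
Let $\mu$ be as in Theorem \ref{main}. Suppose that $s=1$, or that for some $a>0$ the truncated SIOs with kernel $K_a$ are uniformly bounded in $L^2(\mu)$. Then $s\le n$, and $E$ has big pieces of bi-Lipschitz images of subsets of $\R^s$. If $s=1$, then $E$ is contained in a closed connected $1$-regular set.
\end{corollary}

F\"assler and Orponen \cite{FO} proved that $\Rz$ is bounded on regular curves in $\He^1$, so for $n=s=1$ we obtain a characterization. We do not prove a converse in the other cases.

Let us explain what is different from $\R^d$. Near a vertical subgroup every normal direction is horizontal, and we will see that flatness improves as the scale decreases. Near a horizontal subgroup this is false. For $2\le s\le n$ consider the subgroup
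$$\Gamma=\{(x,t)\in\R^s\times\R:\ t=x_1,\ x_2\in\Z\}\subset\He^n.$$
Its Haar measure is $s$-regular. Since $\Gamma$ is symmetric about each of its points, $\Rz$ is bounded on it by the $T(1)$ theorem. Yet $\Gamma$ looks like a horizontal subgroup at large scales and like a vertical one at small scales. So horizontal flatness can be lost without any oscillation of the Riesz transform. We show that, whenever this happens, a vertical flat piece appears nearby. Vertical pieces persist, and so the number of such losses can be controlled.

The vertical direction is handled with the idea of \cite{CL}. There, a nonnegative vertical kernel measures the failure of a set to be horizontal, and a triangle inequality converts it into areas of projected triangles. For us, the last component of $\Rz$ becomes $K_2$ wherever it has a sign, and this excludes stacks of horizontal sheets. In Section \ref{s:vert} we use the identity behind that triangle inequality in both directions, to prove a Carleson estimate for $K_4$ on the horizontal part of $E$. The Riesz transform gives us no direct access to this estimate, and it is what completes the proof of \eqref{sgl}.

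Several other ingredients come from earlier work. The touching argument is due to Vihtil\"a \cite{V} and, in $\He^n$, to \cite{CM}; we combine it with Bony's propagation argument \cite{Bo}. Reflectionless limits and the packing of oscillations come from \cite{NTV,JN}. Improvement of flatness by linearization goes back to De Giorgi, and to \cite{CRS} for nonlocal problems. The positivity used in Lemma \ref{liou} is classical, see \cite{FH}. Since $\R^n\times\{0\}\subset\He^n$, Theorem \ref{main} contains the Euclidean theorem of \cite{O}. We do not use that theorem, and we claim no priority for it or for the parts of our argument that make sense in $\R^d$.

The closest previous results in $\He^n$ concern other operators. For $n=s=1$, boundedness of $K_2$ \cite{CL}, and even of $K_4$ \cite{CLZ}, implies that $E$ lies in a regular curve; see also \cite{Z}. Hoffman and Jaye \cite{HJ} studied David--Semmes theorems in parabolic space and in $\He^n$ when a whole class of SIOs is bounded. The parabolic Riesz transform is treated in \cite{H,HHM} under additional geometric hypotheses. For geometric lemmas on low-dimensional sets in $\He^n$ see \cite{FPZ}.

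\section{Preliminaries}

We write $p=(z_p,t_p)$ and $\pi(p)=z_p$. Balls are closed, and $B_r=B(0,r)$. Implicit constants may depend on $n$, $s$, $C_0$ and the bound for $\Rz^\ve$. The vertical displacement $t(p,q)=t_{p^{-1}q}=t_q-t_p-\omega(z_p,z_q)$ satisfies
\begin{equation}\label{tri}
t(p,p'')=t(p,p')+t(p',p'')+\omega(z_{p'}-z_p,z_{p''}-z_p).
\end{equation}
This is the identity behind the $NH^2$ triangle inequality of \cite{CL}. The kernel $\Rz$ is smooth away from $0$ and homogeneous of degree $-s$, and $\Rz(p^{-1})=-\Rz(p)$. By \cite[Proposition 1.7]{FS},
$$|\Rz(q^{-1}p)-\Rz(q^{-1}p')|\lesssim \frac{d(p,p')}{d(p,q)^{s+1}}\qquad\text{if } d(p,p')\le \tfrac12d(p,q).$$
The same estimate holds for $N^{-s-1}$, with exponent $s+2$.

Let $\M$ be the set of $s$-regular measures $\nu$ with constant $C_0$, with $0\in\spt\nu$ and $\diam\spt\nu\ge1$. Under weak convergence $\M$ is a compact metrizable space, and we fix a metric $\varrho$ on it. Weak convergence in $\M$ implies local Hausdorff convergence of the supports.

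For $p\in\spt\nu$ set $\nu_{p,r}(S)=r^{-s}\nu(p\,\delta_rS)$. A \emph{blow-up of $\nu$ near $p$} is a weak limit of measures $\nu_{p_i,r_i}$, where $p_i\in\spt\nu$, $p_i\to p$ and $r_i\to0$. It is a \emph{tangent at $p$} if $p_i=p$ for all $i$. By a diagonal argument, any blow-up of a blow-up near $p$ is again a blow-up near $p$.

A measure in $\M$ is \emph{flat} if it is a Haar measure of some $W\in\G_s$. Let $\F_m$ be the set of flat measures with $\dim\pi(W)=m$. Thus $\F_{s-2}$ consists of the vertical ones and $\F_s$ of the horizontal ones. These two sets are compact and disjoint. Statements about $\F_m$ are to be ignored when it is empty.

A \emph{test function} for $\nu$ is a compactly supported Lipschitz function $\psi$ with $\int\psi\,d\nu=0$. We define
\begin{align*}
\langle\Rz\nu,\psi\rangle&=\lim_{M\to\infty}\frac12\iint_{B_M\times B_M}\Rz(q^{-1}p)(\psi(p)-\psi(q))\,d\nu(p)\,d\nu(q),\\
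\En_\nu(\psi)&=\iint\frac{|\psi(p)-\psi(q)|^2}{d(p,q)^{s+1}}\,d\nu(p)\,d\nu(q).
\end{align*}
Suppose that $\spt\psi\subset B(p,a)$ and $M\ge2a$. If we integrate only over $B\times B$, where $B$ is a ball containing $B(p,M)$, the error in the first formula is $O(a\|\psi\|_{L^1(\nu)}/M)$. The pairs at distance at most $\rho$ contribute $O_\psi(\rho)$.

For $A\ge1$ let
$$o_A(\nu)=\sup\big\{|\langle\Rz\nu,\psi\rangle|:\ \spt\psi\subset B_A,\ \En_\nu(\psi)\le1\big\}+\mathbf 1_{\{\diam\spt\nu<A\}},$$
where $\psi$ ranges over test functions. We call $\nu\in\M$ \emph{reflectionless} if $o_A(\nu)=0$ for every $A$. By the two error estimates above,
\begin{equation}\label{limit}
\nu_i\to\nu,\quad A_i\to\infty,\quad o_{A_i}(\nu_i)\to0\quad\Longrightarrow\quad \nu\text{ is reflectionless}.
\end{equation}
Here a test function $\psi$ for $\nu$ is replaced by $\psi-c_i\psi_0$, with $\psi_0$ a fixed bump function and $c_i\to0$. In particular, blow-ups of reflectionless measures are reflectionless.

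We use dyadic cubes on $E$ \cite{Ch}, keeping only the side lengths $\ell(Q)=\theta^j\le\diam E$. The number $\theta\le1/2$ is a power of $2$ that will be fixed in Proposition \ref{decay}. Each generation is a partition of $E$, and the generations are nested. Moreover $\diam Q\le\ell(Q)$, and $E\cap B(p_Q,c\ell(Q))\subset Q$ for some $p_Q\in Q$. We write $\nu_Q=\mu_{p_Q,\ell(Q)}\in\M$.

A family $\mathcal A$ of cubes is \emph{Carleson} if $\sum_{Q\in\mathcal A,\,Q\subset Q_0}\mu(Q)\lesssim\mu(Q_0)$ for every cube $Q_0$. A cube $P$ is \emph{$D$-close} to $Q$ if $D^{-1}\le\ell(P)/\ell(Q)\le D$ and $d(p_P,p_Q)\le D\ell(Q)$. The cubes that are $D$-close to members of a Carleson family again form a Carleson family.

The next lemma is the only place where we use the boundedness of $\Rz^\ve$.

\begin{lemma}\label{osc}
For every $A\ge1$ and every cube $Q_0$,
$$\sum_{Q\subset Q_0}o_A(\nu_Q)^2\mu(Q)\lesssim_A\mu(Q_0).$$
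\end{lemma}

\begin{proof}
Constants in this proof depend on $A$. The indicator in $o_A$ affects boundedly many generations, so we ignore it. For each $Q\subset Q_0$ let $\psi_Q$ be a test function for $\mu$, supported in $B_Q=B(p_Q,A\ell(Q))$, with $\En_\mu(\psi_Q)\le\ell(Q)^{s-1}$. After rescaling, we have to show that
\begin{equation}\label{bessel}
\sum_{Q\subset Q_0}\ell(Q)^{-s}|\langle\Rz\mu,\psi_Q\rangle|^2\lesssim\mu(Q_0).
\end{equation}

If $f_Q$ is the mean of a function $f$ on $B_Q$, then
$$\int_{B_Q}|f-f_Q|^2d\mu\lesssim\ell(Q)\iint_{B_Q\times B_Q}\frac{|f(p)-f(q)|^2}{d(p,q)^{s+1}}\,d\mu\,d\mu.$$
In particular $\|\psi_Q\|_2^2\lesssim\ell(Q)^s$. Given finitely many scalars $a_Q$, put
$$F_j=\sum_{\ell(Q)=\theta^j}a_Q\psi_Q,\qquad b_j^2=\theta^{js}\sum_{\ell(Q)=\theta^j}a_Q^2.$$
The balls $B_Q$ of one generation have bounded overlap, so $\En_\mu(F_j)\lesssim\theta^{-j}b_j^2$. For $k\ge j$, the cancellation of the $\psi_Q$ and the Cauchy--Schwarz inequality give
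$$\Big|\int F_jF_k\,d\mu\Big|\lesssim b_k\big(\theta^k\En_\mu(F_j)\big)^{1/2}\lesssim\theta^{(k-j)/2}b_jb_k.$$
Thus $\|\sum_jF_j\|_2^2\lesssim\sum_jb_j^2$. By duality, $\sum_Q\ell(Q)^{-s}|\int F\psi_Q\,d\mu|^2\lesssim\|F\|_2^2$ for all $F\in L^2(\mu)$.

Let $F$ be a weak limit of $\Rz^\ve\mathbf 1_{B(p_{Q_0},4A\ell(Q_0))}$ along a sequence $\ve\to0$. Then $\|F\|_2^2\lesssim\mu(Q_0)$, and
$$\langle\Rz\mu,\psi_Q\rangle=\int F\psi_Q\,d\mu+O\big(\ell(Q)^{s+1}/\ell(Q_0)\big).$$
The errors contribute a geometric series, and \eqref{bessel} follows.
\end{proof}

\section{Reflectionless measures}

We first determine which supports are possible. Here $s$ is not yet known to be an integer.

\begin{lemma}\label{sign}
Let $\nu$ be reflectionless, and let $h$ be a real linear function of $z$ or one of the functions $\pm t$. If $h\ge0$ on $\spt\nu$, then every tangent of $\nu$ at $0$ is supported in $\{h=0\}$.
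\end{lemma}

\begin{proof}
Let $\varphi_r\ge0$ be supported in $B_r$, with $\int\varphi_r\,d\nu=1$ and Lipschitz constant $\lesssim r^{-s-1}$. Let $M>2r$. Treating $B_{2r}\times B_{2r}$ separately and using the kernel estimates, we get
$$\frac12\iint_{B_M\times B_M}\Rz(q^{-1}p)(\varphi_r(p)-\varphi_r(q))\,d\nu\,d\nu=-\int_{B_M\setminus B_r}\Rz\,d\nu+O(1).$$
Since $\varphi_r-\varphi_1$ is a test function, $|\int_{B_1\setminus B_r}\Rz\,d\nu|\lesssim1$ for all $r<1$. The component of $\Rz$ corresponding to $h$ is nonnegative on $\spt\nu$, so it is integrable on $B_1$. Its integral over $B_r$ therefore tends to $0$ with $r$. By scale invariance, its integral against any tangent at $0$ vanishes.
\end{proof}

\begin{lemma}\label{dich}
Let $\nu$ be reflectionless and supported in a homogeneous subgroup $W$, and let $V=\pi(W)$. Then one of the following holds:
\begin{enumerate}
\item $\spt\nu$ is a homogeneous subgroup whose projection is $V$;
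\item some blow-up of $\nu$ is supported in a homogeneous subgroup whose projection is a proper subspace of $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (2) fails, and write $S=\spt\nu$. For $v\in V$ let $X_v(q)=(v,\omega(z_q,v))$. The flow of this vector field is right multiplication by $(\tau v,0)$, $\tau\in\R$.

Let $x\in\R^{2n+1}$, and let $q_0\in S$ minimize the Euclidean distance to $x$. Define $h(v)=(q_0-x)\cdot X_v(q_0)$. For $q$ in a bounded subset of $W$,
$$|q_0\delta_rq-x|^2=|q_0-x|^2+2r\,h(z_q)+O(r^2).$$
So any tangent at $q_0$ is supported in $W\cap\{h\ge0\}$. By Lemma \ref{sign}, $\nu$ has a blow-up supported in the subgroup $W\cap\{h=0\}$. Since (2) fails, $h$ vanishes on $V$.

Now let $p\in S$, $v\in V$, $x(\tau)=p\,(\tau v,0)$ and $f(\tau)=\dist(x(\tau),S)^2$. If $q_0\in S$ is nearest to $x=x(\tau)$, the upper right derivative of $f$ at $\tau$ is at most
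$$2(x-q_0)\cdot X_v(x)=2(x-q_0)\cdot(X_v(x)-X_v(q_0))\lesssim|v|f(\tau).$$
By Gronwall's inequality $f=0$ for $\tau\ge0$. Hence $S$ is invariant under right multiplication by $V\times\{0\}$.

If $V$ is not isotropic, then $V\times\{0\}$ generates $V\times\R$, and so $S=V\times\R$. Otherwise $S=V\times T$, where $T\subset\R$ is closed and contains $0$. We may assume that $T\ne\R$. Let $t_0$ be an endpoint of a component of $\R\setminus T$. On the support of a tangent at $(0,t_0)$, the function $t$ has one sign. By Lemma \ref{sign}, a further tangent has support $V\times\{0\}$, and therefore $\dim V=s$.

Covering the sheets $V\times\{\tau\}$, $\tau\in T$, by small balls, we see that each of them has measure $\gtrsim r^s$ in $B_r$ for large $r$. So $T$ is finite. Suppose that it has more than one point. Choose smooth compactly supported functions $\varphi_\pm\ge0$ with $\int\varphi_\pm\,d\nu=1$, whose restrictions to $S$ are supported in the highest and in the lowest sheet, respectively. For $p$ in one of these sheets, $t(q,p)=t_p-t_q$ has one sign as $q$ ranges over $S$. The last component of $\langle\Rz\nu,\varphi_+-\varphi_-\rangle$ is thus the absolutely convergent integral
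$$\iint(\varphi_+(p)+\varphi_-(p))\,K_2(q^{-1}p)\,d\nu(q)\,d\nu(p)>0.$$
This is a contradiction. Hence $T=\{0\}$ and (1) holds.
\end{proof}

Next we prove two Liouville theorems on a subgroup $W\in\G_s$. Integrals on $W$ are taken with respect to Lebesgue measure, which is a Haar measure. We write $(f*k)(q)=\int_Wf(p)k(p^{-1}q)\,dp$.

\begin{lemma}\label{weight}
Let $k,g$ be real functions on $W$, integrable against every power of $1+N$, such that $k*g=g*k$ and
\begin{equation}\label{coer}
\|\varphi*g\|_2^2\le C\langle\varphi*k,\varphi\rangle\qquad\text{for all real }\varphi\in L^2(W).
\end{equation}
Let $M$ be a positive integer. If $f$ is real, $(1+N)^{-M}f\in L^2(W)$ and $f*k=0$, then $f*g^{*(2M+1)}=0$.
\end{lemma}

\begin{proof}
Let $w=(1+\ve N)^{-M}$ with $0<\ve\le1$. We have $|w(pq)-w(p)|\lesssim_M\ve(1+N(q))^{M+1}w(p)$. By Young's inequality,
$$\|w(f*h)-(wf)*h\|_2\le C'\ve\|wf\|_2\qquad\text{for }h=k\text{ and }h=g.$$
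Applying \eqref{coer} to $\varphi=wf$, we obtain $\|w(f*g)\|_2^2\le C''\ve\|wf\|_2^2$. The function $f*g$ satisfies the same hypotheses as $f$, so we can iterate. Since $\|wf\|_2^2=O(\ve^{-2M})$, we get $\|w(f*g^{*(2M+1)})\|_2^2=O(\ve)$. Now let $\ve\to0$.
\end{proof}

Let $\mathcal S_0$ be the space of Schwartz functions on $W$ with integral zero, and let
$$\Lo\varphi(p)=\mathrm{p.v.}\int_W\frac{\varphi(p)-\varphi(q)}{d(p,q)^{s+1}}\,dq.$$
For $\varphi\in\mathcal S_0$, the principal value convolution $\varphi*\Rz$ is $O((1+N)^{-s-1})$, and $\Lo\varphi$ is $O((1+N)^{-s-2})$. The constants are controlled by Schwartz seminorms.

\begin{lemma}\label{liou}
Let $f$ be a real function on $W\in\G_s$.
\begin{enumerate}
\item If $f$ is bounded and $\int f\,(\varphi*\Rz)=0$ for all $\varphi\in\mathcal S_0$, then $f$ is constant.
\item If $\int_{W\cap B_r}f^2=O(r^{s+3})$ as $r\to\infty$ and $\int f\,\Lo\varphi=0$ for all $\varphi\in\mathcal S_0$, then $f$ is an affine function of $z$.
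\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $W$ is horizontal or $W=\{0\}\times\R$. Both operators are then Fourier multipliers whose symbols are smooth and nonzero away from the origin. So $f$ is a polynomial, and its growth gives the result.

Now let $W=V\times\R$ with $m=\dim V=s-2\ge1$. Our first goal is to show that $f$ is a polynomial in $t$.

Decompose $V$ orthogonally into the null space of $\omega|_V$ and mutually $\omega$-orthogonal planes. The functions that are invariant under the rotations of these planes form a convolution algebra. Each of them is invariant under the anti-automorphism $(z,t)\mapsto(Uz,t)$, where $U$ acts by a reflection in each plane. So this algebra is commutative. It contains the integrable functions of $(|z|,t)$. Approximating $\Lo$ by its truncations, we see that $\Lo$ commutes with convolution by Schwartz functions in this algebra.

Let $\widehat{\ }$ denote the Fourier transform in $t$, with dual variable $\lambda$. Fix an even function $0\le\chi\in C_c^\infty(\R\setminus\{0\})$. For $\tau\ge1$ define the real, even Schwartz function $\gamma_\tau$ by
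$$\widehat{\gamma_\tau}(z,\lambda)=\chi(\lambda)e^{-\tau|\lambda||z|^2}.$$
Convolution with $\gamma_\tau$ is a nonnegative operator on $L^2(W)$. Indeed, with $\sigma=\tau|\lambda|$, its kernel at frequency $\lambda$ is $\chi(\lambda)$ times
$$e^{-\sigma|z-z'|^2-i\lambda\omega(z,z')}=e^{-\sigma|z|^2}e^{-\sigma|z'|^2}\exp\big((\sigma-\lambda)\langle z,z'\rangle+(\sigma+\lambda)\overline{\langle z,z'\rangle}\big).$$
This is positive definite by Schur's product theorem, because $\sigma\ge|\lambda|$. For $a\ge2$ put $g=\int_a^{2a}\gamma_\tau\,d\tau$. In each case we will find a function $k$ to which Lemma \ref{weight} applies.

\emph{Case (1).} The last component of $\Rz$ is a constant multiple of $\partial_tN^{-m}$, and
$$N^{-m}=(|z|^2+it)^{-m/4}(|z|^2-it)^{-m/4}=c\int_0^\infty\!\!\int_0^\infty e^{-(x+y)|z|^2+i(y-x)t}(xy)^{\frac m4-1}dx\,dy.$$
Substitute $\lambda=y-x$ and $\tau|\lambda|=x+y$. For $\lambda\neq0$, the Fourier transform in $t$ of this component is then a nonzero constant times
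$$\lambda|\lambda|^{\frac m2-1}\int_1^\infty e^{-\tau|\lambda||z|^2}(\tau^2-1)^{\frac m4-1}d\tau.$$
Let $k=\int_1^\infty\gamma_\tau\,(\tau^2-1)^{\frac m4-1}d\tau$. All moments of $|k|$ are finite, since those of $|\gamma_\tau|$ are $O(\tau^{-m/2})$. For every Schwartz function $\varphi$, the function $\varphi*k$ is the last component of $\varphi'*\Rz$ for some $\varphi'\in\mathcal S_0$. Hence $f*k=0$. By positivity,
$$\|\varphi*g\|_2^2\lesssim_{a,\chi}\langle\varphi*g,\varphi\rangle\lesssim_a\langle\varphi*k,\varphi\rangle,$$
which is \eqref{coer}.

\emph{Case (2).} Let $k=\Lo(g*g)$. It decays rapidly, because for every $j$ the function $g*g$ is the $j$-th derivative in $t$ of a Schwartz function. By commutativity $\varphi*k=\Lo(\varphi*g*g)$, so $f*k=0$.

Let $c=(0,t_1)$, with $t_1>0$ so small that $|e^{i\lambda t_1}-1|$ is bounded below on $\spt\chi$. Write $c=q\,(q^{-1}c)$ and average over $q\in W\cap B_{N(c)}$. For $\psi=\varphi*g$, Plancherel's theorem and the triangle inequality give
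$$\|\psi\|_2^2\lesssim_\chi\|\psi(\cdot\,c)-\psi\|_2^2\lesssim_\chi\int_W\frac{\|\psi(\cdot\,q)-\psi\|_2^2}{N(q)^{s+1}}\,dq=2\langle\Lo\psi,\psi\rangle=2\langle\varphi*k,\varphi\rangle.$$
Again \eqref{coer} holds.

In both cases $f*g^{*j}=0$, with $j$ independent of $a$. As $a\to\infty$, the operators of convolution with $a^{\frac m2-1}g$ converge on the Schwartz space to a multiple of the Fourier multiplier $\chi(\lambda)|\lambda|^{-m/2}$. Since $\chi$ was arbitrary, $\widehat f$ is supported in $\{\lambda=0\}$. Thus $f=\sum_{j\le J}f_j(z)t^j$ for some $J$.

In case (1), boundedness gives $J=0$. We have $\int_\R z\,N^{-s-1}dt=c\,z/|z|^{m+1}$. So integrating the equation in $t$ reduces it to the Euclidean Riesz transform on $V$, and $f_0$ is constant.

In case (2) we may assume that $f_J\neq0$. Test the equation with $\partial_t^J\varphi$ and integrate by parts in $t$. Since $\int_\R N^{-s-1}dt=c|z|^{-m-1}$, we find that $f_J$ annihilates $(-\Delta)^{1/2}\phi$ for every Schwartz function $\phi$ on $V$ whose Fourier transform vanishes near $0$. So $f_J$ is a polynomial. Then $\int_{W\cap B_r}f^2\ge c\,r^{s+4J}$ for large $r$, and so $J=0$. The growth bound now shows that $f_0$ has degree at most one.
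\end{proof}

\begin{proposition}\label{rigid}
Let $\nu$ be reflectionless.
\begin{enumerate}
\item Near every point of its support, $\nu$ has a flat blow-up. In particular, $s$ is an integer.
\item If $\spt\nu\subset V\times\R$ with $\dim V=s-2$, then $\nu\in\F_{s-2}$.
\item If $\spt\nu\subset V\times\R$ with $\dim V=s$, then either $\nu\in\F_s$ or $\nu$ has a blow-up in $\F_{s-2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first show that if $\spt\nu$ is a homogeneous subgroup $W$, then $\nu$ is flat. By regularity $W\in\G_s$ and $\nu=f\,dp$, with $f$ bounded above and below. Convolution with $\mathrm{p.v.}\,\Rz$ is bounded on $L^2(W)$, since the kernel is odd, smooth and homogeneous \cite{KS}. So $f*\Rz$ is defined modulo constants and is locally in $L^2$. It is orthogonal in $L^2(\nu)$ to all test functions, and hence it is constant. This gives the hypothesis of Lemma \ref{liou}(1), so $f$ is constant.

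For (1), take a tangent at the given point and apply Lemma \ref{dich} repeatedly, starting with $W=\He^n$. The dimension of the projection cannot drop forever.

For (2), note that a subgroup whose projection is smaller than $V$ has Hausdorff dimension at most $s-1$, so it carries no $s$-regular measure. Hence the first alternative of Lemma \ref{dich} holds.

For (3), the first alternative gives $\nu\in\F_s$. The second one leads, as in (1), to a flat blow-up whose projection has dimension less than $s$. This blow-up is vertical.
\end{proof}

By Lemma \ref{osc} there are cubes $Q_i$ with $o_i(\nu_{Q_i})\to0$. So reflectionless measures exist, by \eqref{limit}, and from now on $s$ is an integer.

\section{Horizontal fluctuations}

For $m\in\{s-2,s\}$ and $\nu\in\M$ we define the horizontal excess
$$e_m(\nu)=\inf_L\ \sup_{r\ge1}\Big(\frac1{r^{s+3}}\int_{B_r}\dist(z_q,L)^2\,d\nu(q)\Big)^{1/2},$$
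where $L$ ranges over the real affine $m$-planes in $\C^n$. For $L$ passing through $0$, the expression in parentheses is $O(1/r)$. The following properties are then immediate.
\begin{itemize}
\item We have $e_m\lesssim1$, and $e_m(\nu)\to0$ as $\varrho(\nu,\F_m)\to0$.
\item If $\nu_i\to\nu$ and $e_m(\nu_i)\to0$, then $\spt\nu\subset V\times\R$ for some subspace $V$ of dimension $m$.
\item If $p\in B_2\cap\spt\nu$, then $e_m(\nu_{p,\theta})\lesssim_\theta e_m(\nu)$.
\end{itemize}

\begin{proposition}\label{decay}
There are constants $\theta,\delta_0,A_0,C_1$, depending only on $n$, $s$ and $C_0$, with the following property. If $\nu\in\M$, $\varrho(\nu,\F_m)\le\delta_0$ and $p\in B_2\cap\spt\nu$, then
\begin{equation}\label{dec}
e_m(\nu_{p,\theta})\le\tfrac12e_m(\nu)+C_1o_{A_0}(\nu).
\end{equation}
\end{proposition}

\begin{proof}
The value of $\theta$ is specified at the end of the proof. If the statement fails for this $\theta$, there are measures $\nu_i\to\nu\in\F_m$ and points $p_i\in B_2\cap\spt\nu_i$ such that, with $e_i=e_m(\nu_i)$,
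$$e_m((\nu_i)_{p_i,\theta})>\tfrac12e_i+i\,o_i(\nu_i).$$
The left side is $O_\theta(e_i)$. So $e_i>0$ and $\eta_i:=2o_i(\nu_i)/e_i\to0$. Also $e_i\to0$. Let $W=\spt\nu$ and $V=\pi(W)$.

Choose planes $L_i$ that realize $e_i$ up to a factor $2$, and affine maps $y_i:\C^n\to\R^{2n-m}$ with $|y_i|=\dist(\cdot,L_i)$. The functions $u_i(q)=y_i(z_q)/e_i$ satisfy
\begin{equation}\label{growth}
\int_{B_r}|u_i|^2\,d\nu_i\le4r^{s+3},\qquad r\ge1.
\end{equation}
After passing to a subsequence, $u_i\nu_i\to u\nu$ weakly, where $u$ satisfies the same bound. Until the last step we work with one component of $u_i$ at a time.

\emph{The equation.} Put
$$\En_i^M(u_i,\psi)=\iint_{B_M\times B_M}\frac{(u_i(p)-u_i(q))(\psi(p)-\psi(q))}{d(p,q)^{s+1}}\,d\nu_i\,d\nu_i.$$
Let $\psi$ be a test function for $\nu_i$ supported in $B_a$, where $1\le a\le i$. As $M\to\infty$, this expression tends to $2/e_i$ times a component of $\langle\Rz\nu_i,\psi\rangle$ normal to $L_i$. For $M\ge2a$ the difference between the two is
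$$2\int_{q\notin B_M}\int\psi(p)\,\frac{u_i(p)-u_i(q)}{d(p,q)^{s+1}}\,d\nu_i(p)\,d\nu_i(q).$$
The term with $u_i(p)$ is $O(M^{-1})\int|\psi u_i|\,d\nu_i$. In the term with $u_i(q)$ we may subtract $N(q)^{-s-1}$ from the kernel. By \eqref{growth}, $\int_{q\notin B_M}|u_i|N^{-s-2}d\nu_i\lesssim M^{-1/2}$. Therefore
\begin{equation}\label{eqn}
|\En_i^M(u_i,\psi)|\le\eta_i\En_{\nu_i}(\psi)^{1/2}+C_aM^{-1/2}\|\psi\|_{L^2(\nu_i)}.
\end{equation}

\emph{The energy bound.} Let $0\le\zeta\le1$ be a Lipschitz function supported in $B_a$ and equal to $1$ on $B_{a/2}$. Let $w=u_i-c_i$, where the constant $c_i=O_a(1)$ is chosen so that $\psi=\zeta^2w$ is a test function. We have
$$(w(p)-w(q))(\psi(p)-\psi(q))=(\zeta w(p)-\zeta w(q))^2-w(p)w(q)(\zeta(p)-\zeta(q))^2.$$
By \eqref{growth}, the last term contributes $O_a(1)$ to $\En_i^{2a}(u_i,\psi)$. The pairs outside $B_{2a}\times B_{2a}$ contribute $O_a(1)$ to $\En_{\nu_i}(\zeta w)$. Also $\En_{\nu_i}(\psi)\lesssim_a\En_{\nu_i}(\zeta w)+1$. Thus \eqref{eqn} gives
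$$\En_{\nu_i}(\zeta w)\lesssim_a1+\En_{\nu_i}(\zeta w)^{1/2}.$$
This energy is finite, because $u_i$ is Lipschitz. Hence for every $b\ge1$ and all large $i$,
\begin{equation}\label{cacc}
\iint_{B_b\times B_b}\frac{|u_i(p)-u_i(q)|^2}{d(p,q)^{s+1}}\,d\nu_i\,d\nu_i\lesssim_b1.
\end{equation}

\emph{The limit.} Let $\varphi\in C_c^\infty(W)$ have integral zero. Extend it smoothly to $\He^n$, and correct it by $o(1)$ times a fixed bump function to obtain test functions $\psi_i$ for $\nu_i$. By \eqref{cacc} and the Cauchy--Schwarz inequality, the pairs at distance at most $\rho$ contribute $O_{M,\varphi}(\rho^{1/2})$ to $\En_i^M(u_i,\psi_i)$. The remaining part is linear in $u_i$ and passes to the weak limit. In \eqref{eqn} let $i\to\infty$, then $\rho\to0$, and then $M\to\infty$. We obtain $\int_Wu\,\Lo\varphi=0$, and by density this holds for all $\varphi\in\mathcal S_0$.

By Lemma \ref{liou}(2), $u(q)=F(z_q)$ with $F$ affine on $V$. Extend $F$ to $\C^n$ by orthogonal projection onto $V$. By \eqref{growth},
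$$|F(z)|\lesssim1+|z|,$$
with a constant that does not depend on $\theta$.

The convergence is in fact strong. For $0<\rho<1$ let $u_i^\rho(p)$ be the mean of $u_i$ with respect to the measure $(1-d(p,\cdot)/\rho)_+\,\nu_i$. By \eqref{cacc}, $\int_{B_3}|u_i-u_i^\rho|^2d\nu_i\lesssim\rho$. By weak convergence and equicontinuity, $|u_i^\rho-F\circ\pi|\lesssim\rho$ on $B_3\cap\spt\nu_i$ for large $i$. As $\rho$ is arbitrary,
$$\int_{B_3}|u_i-F\circ\pi|^2\,d\nu_i\to0.$$

\emph{The new plane.} For large $i$ the set $L_i'=\{y_i=e_iF\}$ is an $m$-plane, and $\dist(\cdot,L_i')\le2|y_i-e_iF|$. Hence $e_m((\nu_i)_{p_i,\theta})^2$ is at most
$$\sup_{r\ge\theta}\ \frac{4\theta e_i^2}{r^{s+3}}\int_{B(p_i,r)}|u_i-F\circ\pi|^2\,d\nu_i.$$
For $\theta\le r\le1$ this expression is $o(e_i^2)$. For $r\ge1$ it is at most $C\theta e_i^2$ by \eqref{growth}, where $C$ depends only on $n$, $s$ and $C_0$. If $\theta$ was chosen with $C\theta<1/4$, we have a contradiction.
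\end{proof}

Given $0<\delta\le\delta_0$, we call a cube $Q$ \emph{vertical} if $\varrho(\nu_Q,\F_{s-2})\le\delta$, and \emph{horizontal} if $\varrho(\nu_Q,\F_s)\le\delta$. We call it \emph{flat} in either case. We abbreviate $e_m(Q)=e_m(\nu_Q)$.

\begin{proposition}\label{pack}
For every $0<\delta\le\delta_0$, the cubes that are not flat form a Carleson family.
\end{proposition}

\begin{proof}
Call $Q$ \emph{good} if $o_A(\nu_Q)\le\ve$, and \emph{bad} otherwise. For any choice of $A$ and $\ve$, the family $\mathcal B$ of bad cubes is Carleson by Lemma \ref{osc}. Let
$$\V=\{Q:e_{s-2}(Q)\le\kappa\},\qquad \mathcal H=\{Q\text{ horizontal}:e_s(Q)\le\kappa'\},\qquad \mathcal U=\V\cup\mathcal H.$$
We claim that $\kappa,\kappa',D,A,\ve$ can be chosen so that every good cube $Q$ has the following properties.
\begin{enumerate}
\item[(a)] If $Q\in\V$, then $Q$ is vertical.
\item[(b)] If $e_s(Q)\le\kappa'$, then $Q$ is horizontal or some cube of $\V$ is $D$-close to $Q$.
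\item[(c)] $Q$ contains a cube of $\mathcal U$ that is $D$-close to $Q$.
\end{enumerate}
Each property is preserved when $A$ and $D$ increase and $\ve$ decreases. We obtain them in this order, by contradiction, fixing $\kappa$ in (a) and $\kappa'$ in (b). In each case a sequence of counterexamples $Q_i$ has a subsequence for which $\nu_{Q_i}$ tends to a reflectionless measure $\nu$, by \eqref{limit}. The measure $\mu$ may vary with $i$, so the constants depend only on $n$, $s$, $C_0$ and $\delta$.

Property (a) follows from Proposition \ref{rigid}(2). For the other two, suppose that $\nu$ has a blow-up in $\F_m$ near a point $p$. Choose $p'$ near $p$ and a small $r$ so that $\nu_{p',r}$ is very close to $\F_m$. Approximate $p'$ by points of $\spt\nu_{Q_i}$. Let $P_i$ be the cube that contains the corresponding point of $E$ and satisfies $\theta r<\ell(P_i)/\ell(Q_i)\le r$. For large $i$ the measure $\nu_{P_i}$ is as close to $\F_m$ as we wish. So $P_i\in\V$ if $m=s-2$, and $P_i\in\mathcal H$ if $m=s$. The cube $P_i$ is $D$-close to $Q_i$ with $D$ independent of $i$, and $P_i\subset Q_i$ if $p=0$. Now (b) follows from Proposition \ref{rigid}(3), and (c) from Proposition \ref{rigid}(1).

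We also require $A\ge A_0$ and $C_1\ve\le\frac12\min(\kappa,\kappa')$. Then (a) and \eqref{dec} give two more properties of a good cube $Q$.
\begin{enumerate}
\item[(d)] If $Q\in\V$, then $\V$ contains every cube $P$ of the next generation with $d(p_P,p_Q)\le2\ell(Q)$.
\item[(e)] If $Q\in\mathcal H$, then $e_s(P)\le\kappa'$ for every child $P$ of $Q$.
\end{enumerate}

For a family $\mathcal A$, let $\Top(\mathcal A)$ consist of the members that do not have a parent in $\mathcal A$. Call a member an \emph{exit} if one of its children is not in $\mathcal A$. In a chain of nested cubes, there is an exit between any two members of $\Top(\mathcal A)$. So $\Top(\mathcal A)$ is Carleson whenever the exits are. By (d), the exits of $\V$ are bad. Hence $\Top(\V)$ is Carleson.

Suppose that $Q\notin\V$ and that $P\in\V$ is $D$-close to $Q$. We show that some cube of $\mathcal B\cup\Top(\V)$ is $D'$-close to $Q$, where $D'$ depends only on $D$ and $\theta$. Follow the ancestors of $P$ until the side length first exceeds $2D\ell(Q)$. If we meet a cube of $\Top(\V)$ on the way, we are done. Otherwise we reach a cube $\widehat P\in\V$. The ancestor $\widehat Q$ of $Q$ in the next generation satisfies $d(p_{\widehat Q},p_{\widehat P})\le2\ell(\widehat P)$. If $\widehat P$ and all cubes from $\widehat Q$ down to $Q$ were good, then (d) would give $Q\in\V$. So one of them is bad.

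Now let $Q$ be an exit of $\mathcal U$, with a child $Q'\notin\mathcal U$, and suppose that both cubes are good. By (d), $Q\in\mathcal H$. By (e), $e_s(Q')\le\kappa'$, so $Q'$ is not horizontal. By (b), some cube of $\V$ is $D$-close to $Q'$, and the previous paragraph applies to $Q'$. It follows that the exits of $\mathcal U$ are Carleson, and so is $\Top(\mathcal U)$.

Finally, by (c), every good cube outside $\mathcal U$ contains a cube of $\Top(\mathcal U)$ that is $D$-close to it. So the cubes outside $\mathcal U$ are Carleson. By (a), every good cube in $\mathcal U$ is flat.
\end{proof}

\begin{corollary}\label{hsum}
If $\delta$ is small enough, then for every cube $Q_0$,
$$\sum_{\substack{Q\subset Q_0\\ Q\text{ vertical}}}e_{s-2}(Q)^2\mu(Q)+\sum_{\substack{Q\subset Q_0\\ Q\text{ horizontal}}}e_s(Q)^2\mu(Q)\lesssim_\delta\mu(Q_0).$$
\end{corollary}

\begin{proof}
For small $\delta$, a flat cube and a flat child of it are of the same type, because $\F_{s-2}$ and $\F_s$ are disjoint compact sets invariant under rescaling. If a flat cube $Q$ has a flat parent $P$, then \eqref{dec} gives
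$$e_m(Q)^2\le\tfrac12e_m(P)^2+2C_1^2o_{A_0}(\nu_P)^2.$$
For the other flat cubes we use $e_m\lesssim1$ and Proposition \ref{pack}. Multiply by $\mu(Q)$, sum over finitely many generations, and absorb the first term on the right. Lemma \ref{osc} bounds what remains.
\end{proof}

\section{Vertical fluctuations}\label{s:vert}

On horizontal cubes we must still control the vertical coordinate. Let
$$v(Q)^2=\iint_{B_2\times B_2}t(p,q)^2\,d\nu_Q(p)\,d\nu_Q(q)\lesssim1.$$
Since $K_4=t^2/N^{s+4}$, this plays the role of the energy of $K_4$ at the scale of $Q$. Choose a plane $L_Q$ for which $\int_{B_3}\dist(z_q,L_Q)^2d\nu_Q\lesssim e_s(Q)^2$. Let $\omega_Q$ be the supremum of $|\omega(x,y)|$ over unit vectors $x,y$ parallel to $L_Q$.

\begin{lemma}\label{iso}
If $\delta$ is small enough and $Q$ is horizontal, then $\omega_Q\lesssim v(Q)+e_s(Q)$.
\end{lemma}

\begin{proof}
Let $w_p$ be the orthogonal projection of $z_p$ onto $L_Q$. By \eqref{tri},
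$$\iiint_{B_2^3}\omega(w_{p'}-w_p,w_{p''}-w_p)^2\,d\nu_Q\,d\nu_Q\,d\nu_Q\lesssim v(Q)^2+e_s(Q)^2.$$
As $\delta\to0$, the measure $\nu_Q$ approaches a Haar measure of a subgroup $V\times\{0\}$, and $L_Q$ approaches $V$. For a Haar measure of $V\times\{0\}$, the corresponding integral is a positive definite quadratic form on the space of skew forms on $V$. By compactness, the left side is $\gtrsim\omega_Q^2$ when $\delta$ is small.
\end{proof}

\begin{lemma}\label{contr}
There is a constant $C_2$ with the following property. If $k$ is large, $\delta$ is small in terms of $k$, and $Q$ is horizontal, then
$$v(Q)^2\mu(Q)\le C_2\theta^{2k}\sum_Pv(P)^2\mu(P)+C(k)\,e_s(Q)^2\mu(Q).$$
The sum is over the cubes $P$ with $\ell(P)=\theta^k\ell(Q)$ that meet $B(p_Q,3\ell(Q))$.
\end{lemma}

\begin{proof}
Write $\nu=\nu_Q$, $\rho=\theta^k$, $J=40/\rho$ and $\Sigma=\mu(Q)^{-1}\sum_Pv(P)^2\mu(P)$. Implicit constants do not depend on $k$. Let $V\times\{0\}$ be the support of a measure in $\F_s$ within distance $\delta$ of $\nu$. Let $x_p$ be the orthogonal projection of $z_p$ onto $V$. If $\delta$ is small, then $d(p,(x_p,0))\le\rho/100$ for $p\in B_2\cap\spt\nu$, and $\nu(B(a,\rho/10))\gtrsim\rho^s$ for $a\in B_2\cap(V\times\{0\})$.

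Given $p,q\in B_2\cap\spt\nu$, put
$$a_i=\big((1-\tfrac iJ)x_p+\tfrac iJx_q,\,0\big),\qquad 0\le i\le J.$$
Let $p_0=p$ and $p_J=q$. For $0<i<J$ choose the points $p_i$ independently at random, according to the normalized restriction of $\nu$ to $B(a_i,\rho/10)$. Then $p_i\in B_3$ and $d(p_i,p_{i+1})\le\rho$. Write $z_i=z_{p_i}$. Iterating \eqref{tri}, we get
\begin{equation}\label{chain}
t(p,q)=\sum_{i<J}t(p_i,p_{i+1})+\sum_{i<J}\omega(z_i-z_0,z_{i+1}-z_i).
\end{equation}
We estimate both sums in the $L^2$ norm $\|\cdot\|$ taken over $(p,q)\in B_2\times B_2$, with the measure $\nu\times\nu$, and over the random choices.

One of the numbers $i/J$ and $1-i/J$ is at least $1/2$. So the pairs $(p,q)$ for which $a_i$ lies in a given ball of radius $\rho$ have $\nu\times\nu$ measure $\lesssim\rho^s$. Consequently the distribution of $p_i$ is $\lesssim\nu$, and that of $(p_i,p_{i+1})$ is $\lesssim\rho^{-s}\,\nu\times\nu$. The same bounds hold directly at the two ends of the chain. Hence
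$$\|t(p_i,p_{i+1})\|^2\lesssim\rho^{-s}\int_{B_3}\int_{B(p',\rho)}t(p',q')^2\,d\nu(q')\,d\nu(p')\lesssim\rho^4\Sigma.$$
So the first sum in \eqref{chain} has norm $\lesssim\rho\,\Sigma^{1/2}$.

In the second sum we replace each $z_i$ by its projection $w_i$ onto $L_Q$. The error has norm at most $C(k)e_s(Q)$. The points $\pi(a_i)$ are equally spaced on a segment. So we can write $w_i-w_0=ih+\xi_i$, where $h$ and $\xi_i$ are parallel to $L_Q$ and have length $\lesssim\rho$. Summation by parts gives
$$\sum_{i<J}\omega(w_i-w_0,w_{i+1}-w_i)=\sum_{i<J}i\,\omega(h,\xi_{i+1}-\xi_i)+O(J\rho^2\omega_Q)=O(\rho\,\omega_Q).$$
With Lemma \ref{iso} we conclude that
$$v(Q)\lesssim\rho\,\Sigma^{1/2}+\rho\,v(Q)+C(k)e_s(Q).$$
For large $k$ the middle term can be absorbed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We already know that $s$ is an integer. If $Q$ is flat, $p\in Q$ and $\theta\ell(Q)<r\le\ell(Q)$, then $b\beta(p,r)\le\eta$, provided that $\delta$ is small in terms of $\eta$. So \eqref{bwgl} follows from Proposition \ref{pack}.

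For \eqref{sgl} we first show that, for a suitable $\delta$,
\begin{equation}\label{vsum}
\sum_{Q\subset Q_0,\ Q\text{ horizontal}}v(Q)^2\mu(Q)\lesssim\mu(Q_0).
\end{equation}
Restrict this sum to the first $j$ generations below $Q_0$, divide by $\mu(Q_0)$, and let $S_j<\infty$ be the supremum over all $Q_0$. We apply Lemma \ref{contr} to each term. The cubes $P$ that appear lie in boundedly many cubes of the generation of $Q_0$, and each of them appears boundedly many times. These bounds do not depend on $k$. If $\delta$ is small in terms of $k$, no such $P$ is vertical. By Proposition \ref{pack} and Corollary \ref{hsum},
$$S_j\le C\theta^{2k}S_j+C(k,\delta).$$
Here the cubes $P$ that are not flat, and those in the last $k$ generations, have been included in the second term. Fix $k$ so large that $C\theta^{2k}\le1/2$, and then fix $\delta$. Letting $j\to\infty$ gives \eqref{vsum}.

Now let $p\in Q$ and $\theta\ell(Q)<r\le\ell(Q)$. We work in the coordinates of $\nu_Q$, in which $B(p,r)\subset B_2$. If $Q$ is not flat, we use $\beta(p,r)\lesssim1$.

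Suppose that $Q$ is vertical, and let $L$ be a plane that nearly realizes $e_{s-2}(Q)$. By Chebyshev's inequality there is $g\in B(p,r)\cap\spt\nu_Q$ with $\dist(z_g,L)\lesssim e_{s-2}(Q)$. Taking $W=V\times\R$ with $V$ parallel to $L$, we get $\beta(p,r)\lesssim e_{s-2}(Q)$.

Suppose that $Q$ is horizontal. In the same way we choose $g\in B(p,r)\cap\spt\nu_Q$ with
$$\dist(z_g,L_Q)\lesssim e_s(Q),\qquad \int_{B_2}t(g,q)^2\,d\nu_Q(q)\lesssim v(Q)^2.$$
Take a real orthonormal basis of the direction of $L_Q$. Its Hermitian Gram matrix differs from the identity by $O(\omega_Q)$, which is small. The Gram--Schmidt process over $\C$ therefore changes the basis by $O(\omega_Q)$, and the real span $V$ of the new vectors is isotropic. For $W=V\times\{0\}$ and $q\in B_2$,
$$\dist(g^{-1}q,W)\lesssim|t(g,q)|+\dist(z_q,L_Q)+\dist(z_g,L_Q)+\omega_Q.$$
By Lemma \ref{iso}, $\beta(p,r)\lesssim v(Q)+e_s(Q)$.

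The estimate \eqref{sgl} now follows from Proposition \ref{pack}, Corollary \ref{hsum} and \eqref{vsum}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We claim that the vertical cubes are Carleson for every small $\delta$. If $s=1$, there are none. Otherwise, note that $K_a$ has a positive integral over every annulus centred at $0$ with respect to any measure in $\F_{s-2}$. By compactness, if $\delta$ is small, $Q$ is vertical and $p\in Q$, then
$$\int_{\theta\ell(Q)<d(p,q)\le\ell(Q)}K_a(q^{-1}p)\,d\mu(q)\gtrsim_a1.$$
The annuli of different generations are disjoint, and $K_a\ge0$. Therefore
$$\sum_{Q\subset Q_0,\ Q\text{ vertical}}\mu(Q)\lesssim_a\sup_{\ve>0}\int_{Q_0}\int_{B(p_{Q_0},2\ell(Q_0))\setminus B(p,\ve)}K_a(q^{-1}p)\,d\mu(q)\,d\mu(p).$$
The right side is $O(\mu(Q_0))$ by hypothesis, which proves the claim.

By Proposition \ref{pack}, all cubes outside a Carleson family are horizontal. In particular $s\le n$, and \eqref{bwgl} holds with horizontal subgroups only. These subgroups are isometric to Euclidean $\R^s$. So, for every $\eta>0$, outside a Carleson set of pairs $(p,r)$ the ball $E\cap B(p,r)$ is within Gromov--Hausdorff distance $\eta r$ of a ball of radius $r$ in $\R^s$.

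Bate, Hyde and Schul \cite[Theorem B and Section 1.2]{BHS} proved that an $s$-regular metric space with this property has big pieces of bi-Lipschitz images of subsets of $\R^s$. Finally, in a complete, doubling and quasiconvex space such as $\He^n$, a $1$-regular set with big pieces of bi-Lipschitz images of subsets of $\R$ is contained in a closed connected $1$-regular set \cite{FV}.
\end{proof}

\end{document}
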